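\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\capac}{\mathsf{cap}}
\newcommand{\rank}{\mathsf{rank}}
\newcommand{\dprim}{d_{\mathrm{prim}}}
\newcommand{\dsimp}{d_{\mathrm{simp}}}
\newcommand{\dfill}{d_{\mathrm{fill}}}
\newcommand{\fprim}{f_{\mathrm{prim}}}
\newcommand{\fsimp}{f_{\mathrm{simp}}}
\newcommand{\ffill}{f_{\mathrm{fill}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{On the growth of the simplicity index\\ in free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

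\begin{abstract}
The simplicity index of an element $w$ of a free group is the least
index of a subgroup in which $w$ belongs to a proper free factor. The
primitivity index and the non-filling index are defined in the same
manner. We show that the largest simplicity index and the largest
non-filling index of a word of length $n$ are both $n^{1/3+o(1)}$, and
that all three indices of a random word are $n^{1/3+o(1)}$. Earlier
bounds placed these quantities between a power of $\log n$ and $n$. It
follows from our construction that universal traversal sequences for
$\delta$-regular graphs on $N$ vertices, $3\le\delta\le N/16$, have
length $\Omega(\delta N^3/(\log\log N)^2)$. This matches the known
upper bound up to logarithmic factors.
\end{abstract}

\bigskip

Let $F$ be a free group of finite rank $r\ge2$, with a fixed basis $A$.
By a theorem of M.~Hall \cite{Hall}, every non-trivial element $w$ of
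$F$ is part of a basis of some finite index subgroup. Gupta and
Kapovich \cite{GK} introduced three numbers which measure how far down
one has to go. The \textit{primitivity index} $\dprim(w)$ is the least
index of a subgroup in which $w$ is primitive. The \textit{simplicity
index} $\dsimp(w)$ is the least index of a subgroup in which $w$ lies
in a proper free factor. The \textit{non-filling index} $\dfill(w)$ is
the least index of a subgroup which splits over a cyclic group relative
to $w$. They are analogues of the least degree of a cover of a surface
in which a closed curve can be untangled. The problem is to determine
their size, both for a random word of length $n$ and in the worst case.
We write $\fprim(n)$, $\fsimp(n)$ and $\ffill(n)$ for the worst-case
values.

It is shown in \cite{GK} that
$$c\,\frac{\log n}{\log\log n}\le\ffill(n)\le\fsimp(n)\le\fprim(n)\le n,$$
and that a random word has simplicity index at least $c(\log n)^{1/3}$
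and non-filling index at least $c(\log n)^{1/5}$. An appendix by
Bou-Rabee bounds $\fprim$ from below by the residual finiteness growth
of $F$. Combined with the work of Kozma and Thom \cite{KT}, this gives
a lower bound of the form $\exp((\log n)^{1/4-o(1)})$ for $\fprim(n)$.
Kapovich and Simon \cite{KS} later studied the words $a^nb^n$, whose
primitivity index is logarithmic along a subsequence. To our knowledge,
no polynomial lower bound and no sublinear upper bound was known for
any of the three functions.

Our main result (Theorems~\ref{thm random} and~\ref{thm worst}) is that
$\fsimp(n)$, $\ffill(n)$ and the three indices of a random word all lie
between
$$c\,(n/\log n)^{1/3}\qquad\textrm{and}\qquad C\,n^{1/3}(\log\log n)^{2/3}.$$
The lower bound also holds for $\fprim(n)$, but we do not determine the
growth of that function.

A complement to our main result draws on the solution of the Whitehead minimization
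problem by Roig, Ventura and Weil \cite{RVW}. They view a change of
basis as a cut, whose capacity counts the occurrences of a letter in
the new basis, and they shorten a word by finding a minimum cut. We ask
instead how the minimum cut behaves in the subgroups of finite index.
For a random word we find an abrupt transition: up to index about
$n^{1/3}$ no basis of any subgroup shortens the word by more than a
constant factor, and slightly beyond that index its length can be
brought down to 1. The proof has three ingredients:
\begin{itemize}
\item[(1)] a lower bound on the capacity of every cut, and hence on the
length of a word in every basis, in terms of the paths of length 2 that
the word follows in a Schreier graph;
\item[(2)] an estimate on random walks, strong enough to hold in all
small Schreier graphs at once;
\item[(3)] a tower of double covers, each of which divides by nearly 4
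the number of trips that a given path makes between two sets of edges.
\end{itemize}

The first ingredient extends the point of view of \cite{RVW} by means
of an extremal vertex argument, which goes back to Whitehead
\cite{Whitehead} and Stallings \cite{handlebodies}. For cyclic
splittings we adapt to covers a criterion of Cashen and Manning
\cite{CMan}, itself based on \cite{CMac}. The second ingredient is the
method by which Aleliunas, Karp, Lipton, Lov\'asz and Rackoff
\cite{AKLLR} proved the existence of short universal traversal
sequences. As for the third, the use of one double cover and of linear
algebra to hide an edge from a walk is due to Borodin, Ruzzo and Tompa
\cite{BRT}, and Tompa \cite{Tompa} combined it with bounds on the
number of trips along a chain. The step that we believe to be new is
the repeated division by 4. It also settles, up to logarithmic factors,
the length of universal traversal sequences
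(Corollary~\ref{cor uts}).

Section~\ref{sec indices} contains the definitions. In
Section~\ref{sec cuts} we bound the minimum cut from below, and in
Section~\ref{sec covers} we build the tower of covers. The main
theorems and their consequences are in Section~\ref{sec main}.

Throughout, constants may depend on $r$ unless they are said to be
absolute, and \textit{with high probability} means with probability
tending to 1 as $n\to\infty$.

%%%%%%%%%%%%%%%%%%%%%%
\section{The three indices}\label{sec indices}

\subsection{Graphs and subgroups}

Graphs may have loops and multiple edges, and an edge may be crossed in
either direction. A path is \textit{reduced} if it never crosses an
edge and then immediately crosses it back. The \textit{rank} of a
finite connected graph is the number of edges outside a spanning tree.

Consider graphs whose edges are oriented and labeled by letters of $A$.
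Such a graph is \textit{folded} if each letter defines a partial
injection of the vertex set. It is a \textit{Schreier graph} if it is
connected and each letter defines a permutation. The subgroups $H$ of
index $d$ correspond to the Schreier graphs $\Gamma_H$ with $d$
vertices and a base vertex \cite{Stallings}. A word is in $H$ exactly
when it labels a closed path at the base vertex. There are at most
$(d!)^r$ such subgroups, and each has rank $d(r-1)+1$.

A finite connected folded graph can be completed to a Schreier graph
with the same vertices, by extending each partial injection to a
permutation. A finite connected cover of a Schreier graph is a Schreier
graph.

\subsection{Primitive, simple and filling elements}

Let $H$ be a free group of finite rank at least 2 and let $1\ne w\in
H$. We say that $w$ is \textit{primitive} in $H$ if it belongs to a
basis, and \textit{simple} if it belongs to a proper free factor. It is
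\textit{non-filling} if it fixes a vertex in some action of $H$ on a
simplicial tree, without inversions and without a global fixed vertex,
whose edge stabilizers are trivial or infinite cyclic. Otherwise $w$ is
\textit{filling}. We write $\|w\|_H$ for the least length of $w$ over
all bases of $H$. This is the number computed by Whitehead
minimization.

For $1\ne w\in F$, the numbers $\dprim(w)$, $\dsimp(w)$ and $\dfill(w)$
are the least indices of a subgroup which contains $w$ and in which $w$
is, respectively, primitive, simple and non-filling. Each of these
properties implies the next, so
$$\dfill(w)\le\dsimp(w)\le\dprim(w).$$
The functions $\fprim(n)$, $\fsimp(n)$ and $\ffill(n)$ are the
corresponding maxima over the non-trivial words of length at most $n$
that are not proper powers.

\begin{remark}
In \cite{GK}, filling elements are defined by means of very small
actions on $\mathbb R$-trees. An element that is non-filling in that
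sense is non-filling in ours (see \cite{GK}), and a simple element is
non-filling in both senses. Our bounds therefore hold with either
definition.
\end{remark}

\begin{fact}\label{fact edges}
Let $w\in H$ label the closed path $\gamma$ in $\Gamma_H$. If $\gamma$
misses a non-separating edge, then $w$ is simple in $H$. If $\gamma$
crosses some edge exactly once, then that edge is non-separating and
$w$ is primitive in $H$. To see this, write $w$ in the basis given by a
spanning tree that avoids the edge. The corresponding letter does not
occur in the first case, and it occurs once in the second.
\end{fact}

\subsection{Random words}

We let $q=2r-1$, and we denote by $w_n$ a uniformly random reduced word
of length $n$. Given its first $i\ge1$ letters, the next one is uniform
among the $q$ letters that keep the word reduced. The same holds from
right to left. We let $\lambda=\lceil3\log_qn\rceil$.

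\begin{fact}\label{fact random}
With high probability, $w_n$ is not a proper power, and there is no
word $u$ of length $\lambda$ such that both $u$ and $u^{-1}$ are
factors of $w_n$.

Indeed, a proper power of length $n$ has the reduced form $uv^ku^{-1}$
with $k\ge2$. It is determined by $|u|$, $|v|$ and its first $\lfloor
n/2\rfloor$ letters, so proper powers are exponentially rare. Next,
occurrences of $u$ and $u^{-1}$ in a reduced word cannot overlap, since
a non-empty reduced word is not its own inverse. For two given disjoint
positions, the probability that they carry inverse words of length
$\lambda$ is at most $q^{-\lambda}\le n^{-3}$, and there are at most
$n^2$ pairs of positions.
\end{fact}

%%%%%%%%%%%%%%%%%%%%%%
\section{The minimum cut in a finite cover}\label{sec cuts}

\subsection{Cuts and their capacity}\label{sec capacity}

Fix a finite index subgroup $H$ of $F$ and an element $1\ne w\in H$.
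Let $\gamma$ be the cyclically reduced closed path in $\Gamma_H$ that
represents the conjugacy class of $w$ in $H$. We say that a reduced
path \textit{occurs $k$ times} in $\gamma$ if it and its reverse have
$k$ occurrences in total along the cyclic path $\gamma$.

Let $T$ be the universal cover of $\Gamma_H$, and let $\partial T$ be
its space of ends, which is the boundary of $H$. The \textit{lines} of
$w$ are the axes in $T$ of the elements $hwh^{-1}$, one for each coset
$h\langle w\rangle$ in $H$. Since $H$ acts freely on $T$, the number of
lines containing a given segment of $T$ is the number of times its
projection occurs in $\gamma$.

A \textit{cut} is a non-empty, proper, closed and open subset $Y$ of
$\partial T$. Its \textit{capacity} $\capac(Y)$ is the number of lines
with exactly one end in $Y$. This depends only on the action of $H$ on
its boundary, and not on the tree.

\begin{fact}\label{fact letters}
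Let $B$ be any basis of $H$ and let $b\in B$. The edge from $1$ to $b$
in the Cayley tree of $B$ divides the boundary of $H$ into two parts,
and thus defines a cut $Y_b$. The lines with exactly one end in $Y_b$
are those which contain this edge. So $\capac(Y_b)$ is the number of
occurrences of $b^{\pm1}$ in the cyclically reduced form of $w$ over
$B$.
\end{fact}

\begin{example}
Suppose that $H=F$, and that membership in $Y$ depends only on the
first letter of an end. Then $\capac(Y)$ is the capacity of a cut in
the Whitehead graph of $w$. For the bases obtained from $A$ by one
Whitehead automorphism, Fact~\ref{fact letters} amounts to the formula
used in \cite{RVW}: the length changes by the capacity of the cut minus
the degree of the multiplier.
\end{example}

The \textit{branch} defined by an oriented edge $e$ of $T$ is the set
of ends of the reduced rays that start with $e$.

\begin{lemma}\label{lemma extremal}
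Let $Z$ be a branch or the whole of $\partial T$, and consider a
locally constant, non-constant coloring of $Z$ with two colors. Then
there is a segment $\sigma$ of length 2 in $T$ such that every line
containing $\sigma$ has both its ends in $Z$, with different colors.
\end{lemma}

\begin{proof}
Let $o$ be the terminal vertex of the edge that defines $Z$, or any
vertex if $Z=\partial T$. The rays from $o$ to $Z$ form a tree rooted
at $o$. For a vertex $p$ of this tree, let $Z_p$ be the set of ends
whose ray goes through $p$. By compactness only finitely many of the
sets $Z_p$ contain both colors, and $Z_o$ is one of them. Choose such a
$p$ as far from $o$ as possible. Then $p$ has two children $p'$ and
$p''$ such that $Z_{p'}$ and $Z_{p''}$ are monochromatic, of different
colors. Take for $\sigma$ the segment from $p'$ to $p''$.
\end{proof}

\begin{proposition}\label{prop mincut}
Suppose that every reduced path of length 2 in $\Gamma_H$ occurs at
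least $k$ times in $\gamma$. Then every cut has capacity at least $k$,
and $\|w\|_H\ge k\,\rank(H)$.
\end{proposition}

\begin{proof}
Color $\partial T$ according to membership in a cut $Y$. At least $k$
lines contain the segment given by Lemma~\ref{lemma extremal}, so
$\capac(Y)\ge k$. By Fact~\ref{fact letters}, each letter of each basis
of $H$ then occurs at least $k$ times in $w$.
\end{proof}

\subsection{Cyclic splittings}

A splitting over an infinite cyclic group behaves like a cut of
capacity zero in the complement of two ends. Paths of length 3 are
enough to exclude it.

\begin{proposition}\label{prop filling}
If every reduced path of length 3 in $\Gamma_H$ occurs in $\gamma$,
then $w$ is filling in $H$.
\end{proposition}

\begin{proof}
Suppose that $w$ fixes a vertex in an action of $H$ on a tree $S$, as
in the definition of a non-filling element. As $H$ is finitely
generated and has no global fixed vertex, some $g\in H$ is hyperbolic
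on $S$. Let $\varepsilon$ be an edge of its axis and let $C$ be the
stabilizer of $\varepsilon$. Let $\partial C\subset\partial T$ be the
set of ends of the axis of $C$ in $T$, which is empty if $C$ is
trivial.

Choose an equivariant map $f$ from the vertices of $T$ to those of $S$,
and color a vertex $p$ of $T$ by the side of $\varepsilon$ on which
$f(p)$ lies. Let $pp'$ be an edge of $T$. Its translate by $h$ has
endpoints of different colors exactly when $h^{-1}\varepsilon$ lies in
the finite segment $[f(p),f(p')]$, and this confines $h$ to finitely
many cosets $Ch$. So the edges with two colors form finitely many
$C$-orbits, and they accumulate only at $\partial C$. We thus obtain a
locally constant coloring of $\partial T\setminus\partial C$. It is not
constant: no non-trivial power of $g$ lies in $C$, so the two ends of
the axis of $g$ in $T$ are outside $\partial C$, and they have
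different colors.

We claim that a line with both ends outside $\partial C$ has ends of
the same color. Such a line is the axis of a conjugate $u$ of $w$, and
$u$ fixes a vertex $s$ of $S$. Suppose that the colors differ, and let
$p$ be a vertex of the line. After possibly replacing $u$ by $u^{-1}$,
the edge $\varepsilon$ separates $s$ from $u^if(p)$ for all large $i$.
Then $u^{-i}\varepsilon$ lies in $[s,f(p)]$ for all large $i$. Hence a
non-trivial power of $u$ lies in $C$, and the ends of the line are in
$\partial C$. This contradiction proves the claim.

By hypothesis, every segment of length 2 or 3 in $T$ lies on a line. If
$C$ is trivial, the claim contradicts Lemma~\ref{lemma extremal}.
Otherwise, let $L$ be the axis of $C$ in $T$. The branches defined by
the edges that leave $L$ form a partition of $\partial
T\setminus\partial C$, and there is at least one of them at each vertex
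of $L$. By Lemma~\ref{lemma extremal} and the claim, each of these
branches is monochromatic. Two of them that are attached at adjacent
vertices of $L$ are joined by a segment of length 3, hence by a line,
so they have the same color. It follows that the coloring is constant,
a contradiction.
\end{proof}

\subsection{Reading a random word in a Schreier graph}

Let $\Gamma$ be a Schreier graph with $d$ vertices. A \textit{state} is
a reduced path of length 3 in $\Gamma$. We write
$$K=2rq^2d\qquad\textrm{and}\qquad M=2qK^2,$$
so that $K$ is the number of states and $M=O(d^2)$. When a random
reduced word is read in $\Gamma$, the last three edges crossed form a
Markov chain on the states.

\begin{lemma}\label{lemma walk}
For every initial state, every state $z$ and every $t\ge1$:
\begin{itemize}
\item[(1)] the probability that $z$ is not visited at times
$1,\ldots,t$ is at most $2^{-\lfloor t/M\rfloor}$;
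\item[(2)] the probability that $z$ is visited fewer than $t/(40K)$
times at times $1,\ldots,t$ is at most $11e^{-t/(4M)}$.
\end{itemize}
\end{lemma}

\begin{proof}
We first check that the chain is irreducible. Consider the digraph on
the oriented edges of $\Gamma$ in which $e'$ is a successor of $e$ if
$ee'$ is a reduced path. Two edges that enter the same vertex have a
common successor, so all the edges entering or leaving a given vertex
lie in one component. Thus the digraph is connected. Its in-degrees and
out-degrees are all equal to $q$, so it is strongly connected. The
irreducibility of the chain follows.

Each state has $q$ successors and $q$ predecessors. So the stationary
distribution is uniform, and the expected return time to any state is
$K$. Let $h(y,x)$ be the expected time to reach $x$ from $y$, with
$h(x,x)=0$. We have $K=1+\frac1q\sum_yh(y,x)$, where $y$ runs over the
successors of $x$. Hence $h(y,x)\le qK$ for each such $y$. Summing
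along a shortest directed path from $z$ to an arbitrary state $y$, we
get $h(y,z)\le qK^2$.

Let $\tau\ge1$ be the first positive time at which $z$ is visited. For
every initial state we have $\E\tau\le M/2$, and so $\Pr(\tau>M)\le
1/2$. By the Markov property,
$$\Pr(\tau>s+iM)\le2^{-i}\Pr(\tau>s)\qquad(s,i\ge0).$$
This proves (1).

Let $\theta=1/(2M)$. Since $e^\theta-1\le2\theta$ and
$\sum_{i\ge0}2^{-i}e^{(i+1)/2}<10$, we have
$$\E e^{\theta\tau}=1+(e^\theta-1)\sum_{s\ge0}e^{\theta s}\Pr(\tau>s)
\le1+20\theta\sum_{0\le s<M}\Pr(\tau>s).$$
This is at most 11 for every initial state, and at most $1+20\theta
K\le e^{20\theta K}$ if the initial state is $z$. Let $k=\lceil
t/(40K)\rceil$. The time of the $k$-th visit is the sum of a first
hitting time and of $k-1$ independent return times. The probability
that it exceeds $t$ is therefore at most $11e^{20\theta K(k-1)-\theta
t}\le11e^{-\theta t/2}$.
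\end{proof}

\begin{proposition}\label{prop lower}
There is a constant $c>0$ such that, with high probability, the
following holds for every subgroup $H$ of index at most $c(n/\log
n)^{1/3}$ that contains $w_n$: the word $w_n$ is filling in $H$, and
$\|w_n\|_H\ge cn$.
\end{proposition}

\begin{proof}
Let $d_0=c(n/\log n)^{1/3}$. We apply Lemma~\ref{lemma walk}(2), with
$t=n-3$, to each state of each based Schreier graph with at most $d_0$
vertices. The number of these events is at most
$$\exp\big(O(d_0\log d_0)\big)\le\exp\big(C_1c\,n^{1/3}(\log n)^{2/3}\big),$$
and each has probability at most $11\exp(-c_2c^{-2}n^{1/3}(\log
n)^{2/3})$. Here $C_1$ and $c_2$ are positive and depend only on $r$.
If $c$ is small enough, then with high probability none of the events
happens. We may also assume the conclusion of Fact~\ref{fact random}.

Now let $H$ contain $w_n$ and have index $d\le d_0$. The path labeled
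$w_n$ in $\Gamma_H$ contains each reduced path of length 3 at least
$(n-3)/(40K)$ times. Cyclic reduction removes fewer than $\lambda$
edges at each end. So, for large $n$, each reduced path of length 3,
and hence each one of length 2, occurs at least $n/(80K)$ times in the
cyclically reduced path. Then $w_n$ is filling in $H$ by
Proposition~\ref{prop filling}, and Proposition~\ref{prop mincut} gives
$$\|w_n\|_H\ge\frac{n}{80K}\,d(r-1)=\frac{r-1}{160rq^2}\,n.$$
It remains to decrease $c$ if necessary.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\section{Choice of a best double cover}\label{sec covers}

We now look for a small cover in which a given path misses a
non-separating edge. In the terms of Section~\ref{sec capacity}, such
an edge gives a cut of capacity zero. In this section graphs need not
be labeled, and paths need not be reduced.

\subsection{Trips between two sets of edges}

Let $\gamma$ be a closed path in a finite connected graph $\Gamma$. A
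\textit{marking} is a pair $(P,Q)$ of disjoint non-empty sets of edges
whose simultaneous removal leaves $\Gamma$ connected. List cyclically
the edges of $P\cup Q$ crossed by $\gamma$. If $\gamma$ meets both
sets, this list consists of alternating \textit{runs} of edges of $P$
and of edges of $Q$. The number $\nu(P,Q)$ of \textit{trips} is the
number of $Q$-runs, which is also the number of $P$-runs. If $\gamma$
misses one of the two sets, we let $\nu(P,Q)=0$.

Let $x\in\Ft^Q$, extended by 0 to the other edges. The double cover
$\Gamma^x$ has two vertices $(p,0)$ and $(p,1)$ for each vertex $p$ of
$\Gamma$. An edge $e$ from $p$ to $p'$ lifts to edges from $(p,i)$ to
$(p',i+x(e))$, for $i=0,1$. The two copies of $\Gamma\setminus Q$ in
$\Gamma^x$ are its \textit{sheets}, and we write $P_0$ and $P_1$ for
the copies of $P$ in them.

\begin{fact}\label{fact cover}
Suppose that $x\ne0$. The two copies of the connected graph
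$\Gamma\setminus(P\cup Q)$ are joined by a lift of any edge $e$ with
$x(e)=1$. So $\Gamma^x$ is connected and $(P_0,P_1)$ is a marking of
it.

Suppose moreover that $\nu=\nu(P,Q)\ge1$. For $1\le i\le\nu$, let
$\ell_i(x)$ be the sum of the values of $x$ along the $i$-th $Q$-run.
This is a linear form in $x$. Each $P$-run lifts to a single sheet, and
the two $P$-runs on either side of the $i$-th $Q$-run lift to different
sheets exactly when $\ell_i(x)=1$. Consequently, $\gamma$ lifts to a
closed path if and only if $\sum_i\ell_i(x)=0$. For such a lift we have
$$\nu(P_0,P_1)=\tfrac12\,\big|\{i\mid\ell_i(x)=1\}\big|.$$
\end{fact}

\begin{lemma}\label{lemma quarter}
Suppose that $|Q|=k\ge3$ and $\nu(P,Q)\ge1$. Then there is $x\ne0$ such
that $\gamma$ lifts to a closed path in $\Gamma^x$, with
$$\nu(P_0,P_1)\le\frac{\nu(P,Q)}{4\,(1-2^{1-k})}.$$
\end{lemma}

\begin{proof}
The vectors $x$ with $\sum_i\ell_i(x)=0$ form a space $V$ of dimension
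$m\ge k-1$. Each $\ell_i$ takes the value 1 on either $0$ or $2^{m-1}$
of the $2^m-1$ non-zero vectors of $V$. So, for some non-zero $x\in V$,
the proportion of indices $i$ with $\ell_i(x)=1$ is at most
$1/(2(1-2^{-m}))$. We conclude by Fact~\ref{fact cover}.
\end{proof}

\subsection{Missing an edge}

Each application of Lemma~\ref{lemma quarter} doubles the size of the
graph and divides the number of trips by nearly 4. Once there are fewer
trips than independent cycles, linear algebra removes all of them. This
balance accounts for the exponent $1/3$.

\begin{proposition}\label{prop hiding}
Let $\Gamma$ be a finite connected graph of rank $\rho$ and let
$\gamma$ be a path of length $n$ in $\Gamma$. Let $k$ and $j$ be
integers such that
$$3\le k\le\rho/2,\qquad0\le j\le2^{k-2},\qquad4kn<\rho^2\,8^j.$$
Then there are a connected cover of $\Gamma$, of degree at most
$2^{j+2}$, and a lift of $\gamma$ to it that misses a non-separating
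edge. If $\gamma$ is closed, then so is the lift.
\end{proposition}

\begin{proof}
Choose a spanning tree of $\Gamma$. If $\gamma$ is not closed, we close
it by a path in the tree. Among the $\rho$ edges outside the tree, let
$P$ consist of $k$ edges that are crossed least often, and let $Q$
consist of $k$ others. Then $(P,Q)$ is a marking and $\nu(P,Q)\le
kn/\rho$.

We construct a tower of connected double covers, each with a marking
and a closed lift of $\gamma$. If at some stage the lift misses an edge
of the marking, we stop, since that edge is non-separating. So we may
assume that this does not happen before the last step.

\medskip

\textbf{Step 1.}\enspace Apply Lemma~\ref{lemma quarter} $j$ times,
each time replacing $(P,Q)$ by $(P_0,P_1)$. We obtain a cover $\Gamma'$
of degree $2^j$, with a marking $(P,Q)$ such that $|P|=|Q|=k$. Since
$(1-2^{1-k})^j\ge1-j2^{1-k}\ge1/2$, we now have
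$$\nu(P,Q)\le\frac{2kn}{\rho\,4^j}<2^{j-1}\rho.$$
The rank of $\Gamma'$ is $\rho'=2^j(\rho-1)+1$. As $k\le\rho/2$, we get
$\rho'-k\ge2^{j-1}\rho$.

\medskip

\textbf{Step 2.}\enspace Choose a spanning tree of $\Gamma'$ that
avoids $P\cup Q$. Choose also a non-zero $x\in\Ft^Q$ such that the path
lifts to a closed path in $\Gamma''=(\Gamma')^x$. Let $R$ be the set of
the copies, in sheet 1, of the edges that are neither in the spanning
tree nor in $Q$. Thus $|R|=\rho'-k$. The pair $(P_0,R)$ is a marking of
$\Gamma''$, because its complement contains both copies of the tree and
an edge joining them.

Each $R$-run lies between two consecutive crossings of $P_0$. Between
these crossings the path changes sheets, so its projection to $\Gamma'$
goes from $P$ to $Q$ and back to $P$. This portion of the projection
therefore contains a whole $Q$-run, and distinct $R$-runs give distinct
$Q$-runs. Hence
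$$\nu(P_0,R)\le\nu(P,Q)<|R|.$$

\medskip

\textbf{Step 3.}\enspace The linear forms on $\Ft^R$ attached to the
$R$-runs are fewer than $|R|$, so they have a common zero $y\ne0$. By
Fact~\ref{fact cover}, the cover $(\Gamma'')^y$ is connected, and the
path lifts to a closed path that meets only one of the two copies of
$P_0$. The edges of the other copy are non-separating. The total degree
is $2^{j+2}$.
\end{proof}

For $n\ge4$, we let
$$\kappa(n)=2+\lceil\log_2\log_2n\rceil\qquad\textrm{and}\qquad
D(n)=16\,\kappa(n)^{2/3}\,n^{1/3}.$$

\begin{corollary}\label{cor hiding}
Let $n\ge4$ and let $w\in F$ have length at most $n$. Then there is a
Schreier graph with at most $D(n)$ vertices in which $w$ labels a
closed path that misses a non-separating edge.
\end{corollary}

\begin{proof}
Let $k=\kappa(n)$, so that $3\le k\le n$. As $r\ge2$, there is a
surjective morphism $\chi\colon F\to\Z$ with $\chi(w)=0$. The Schreier
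graph $\Gamma$ of $\chi^{-1}(2k\Z)$ has $2k$ vertices and rank
$\rho>2k$, and $w$ labels a closed path in it.

Let $j\ge0$ be the least integer with $k8^j\ge n$. Then
$2^j\le2(n/k)^{1/3}\le n$, so $j\le\log_2n\le2^{k-2}$. Moreover
$4kn\le4k^28^j<\rho^28^j$. Proposition~\ref{prop hiding} yields a cover
with at most $2k\cdot2^{j+2}\le D(n)$ vertices.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\section{Main result}\label{sec main}

\subsection{Making a random word primitive}

For primitivity we need an edge that is crossed exactly once. We obtain
it by reading most of the word in a few graphs given by
Corollary~\ref{cor hiding}, and by using their unused edges as
entrances and exits.

\begin{proposition}\label{prop primitive}
With high probability, $\dprim(w_n)\le8D(n)$.
\end{proposition}

\begin{proof}
For each reduced word $v$ of length at least 4, fix a Schreier graph
$\Gamma_v$ with at most $D(|v|)$ vertices, a closed path labeled $v$ in
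it, and a non-separating edge $e_v$ missed by this path. Let $\Delta_v$
be the connected folded graph $\Gamma_v\setminus\{e_v\}$.

Let $I$ be an interval of at least 4 positions in $w_n$, carrying the
word $v$. Extend the path labeled $v$ in both directions by reading
$w_n$, for as long as it stays in $\Delta_v$. This defines an interval
$\hat I\supseteq I$. For a constant $C_3$, let
$$m(\ell)=\lceil C_3D(\ell)^2\log n\rceil.$$
Suppose that there are at least $m(|I|)$ letters after $I$. The graph
$\Gamma_v$ depends only on $v$, so we may condition on the letters up
to the end of $I$ and apply Lemma~\ref{lemma walk}(1) to a state that
ends with $e_v$. If $C_3$ is large enough, the path crosses $e_v$
within $m(|I|)$ steps, except with probability at most $n^{-3}$. The
same argument applies to the left of $I$. There are at most $n^2$
intervals, so with high probability:
\begin{itemize}
\item[($*$)] whenever $|I|\ge4$ and $w_n$ has at least $m(|I|)$ letters
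on each side of $I$, the interval $\hat I$ extends $I$ by fewer than
$m(|I|)$ letters on each side.
\end{itemize}
We assume ($*$) and the conclusion of Fact~\ref{fact random}, and we
take $n$ large.

Define $L_0=n$, $g_i=m(L_i)+2\lambda+1$ and $L_{i+1}=2g_i+4$. Then
$$L_1=n^{2/3+o(1)},\qquad L_2=n^{4/9+o(1)},\qquad
L_3=n^{8/27+o(1)}\le n^{1/3}.$$
We divide $w_n$ into \textit{blocks} and \textit{gaps}, in three rounds
$i=0,1,2$. Initially the whole word is one gap. At the start of round
$i$, every gap has length at most $L_i$. For each gap $J$ longer than
$L_{i+1}$, let $I$ be obtained from $J$ by deleting $g_i$ positions at
each end, and declare $\hat I$ to be a block. By ($*$), the set
$J\setminus\hat I$ consists of two intervals, with lengths between
$2\lambda+1$ and $g_i$. They replace $J$ as gaps. In the end there are
between 1 and 7 blocks, which alternate with at most 8 gaps. Each gap
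has length between $2\lambda+1$ and $n^{1/3}$.

Take a separate copy of the graph $\Delta_v$ for each block, together
with the path that reads the block in it. For each gap, add an arc that
carries its label and joins the end of the previous path to the start
of the next. The first arc starts, and the last arc ends, at one new
vertex $o$. In this connected graph, $w_n$ labels a closed path at $o$.

Since the intervals $\hat I$ are maximal, no edge of an arc folds with
an edge of a graph $\Delta_v$. The only possible folds are between the
two arcs attached to one graph $\Delta_v$, or between the two arcs
attached to $o$. In such a pair, one arc is read away from the common
vertex and the other towards it. If they can be folded along a word
$u$, then both $u$ and $u^{-1}$ are factors of $w_n$, so $|u|<\lambda$.
We fold each such pair as far as possible. This affects fewer than
$\lambda$ edges at each end of each arc, and the resulting graph is
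folded. Every arc keeps an edge that was not folded, and $w_n$ crosses
that edge exactly once.

The graph has at most $7D(n)+8n^{1/3}\le8D(n)$ vertices. We complete it
to a Schreier graph and apply Fact~\ref{fact edges}.
\end{proof}

\subsection{The growth of the indices}

Propositions~\ref{prop lower} and~\ref{prop primitive} together
describe the indices of a random word.

\begin{theorem}\label{thm random}
Let $r\ge2$. There are constants $c,C>0$ such that, with high
probability,
$$c\,\Big(\frac{n}{\log n}\Big)^{1/3}\le\dfill(w_n)\le\dsimp(w_n)\le
\dprim(w_n)\le C\,n^{1/3}(\log\log n)^{2/3}.$$
Moreover, with high probability, $\|w_n\|_H\ge cn$ for every subgroup
$H$ of index at most $c(n/\log n)^{1/3}$ that contains $w_n$.
\end{theorem}

\begin{theorem}\label{thm worst}
Let $r\ge2$. There is a constant $c>0$ such that, for all large $n$,
$$c\,\Big(\frac{n}{\log n}\Big)^{1/3}\le\ffill(n)\le\fsimp(n)\le
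16\,n^{1/3}\big(2+\lceil\log_2\log_2n\rceil\big)^{2/3}.$$
In particular, $\ffill(n)$ and $\fsimp(n)$ are both $n^{1/3+o(1)}$, and
$\fprim(n)\ge c(n/\log n)^{1/3}$.
\end{theorem}

\begin{proof}
The upper bound follows from Corollary~\ref{cor hiding} and
Fact~\ref{fact edges}. The lower bound follows from
Proposition~\ref{prop lower}, since with high probability $w_n$ is not
a proper power (Fact~\ref{fact random}).
\end{proof}

\subsection{Consequences}

Consider a connected $\delta$-regular graph on $N$ vertices, without
loops or multiple edges, in which the edges at each vertex are numbered
from 1 to $\delta$. A starting vertex and a sequence in
$\{1,\ldots,\delta\}$ determine a walk. The sequence is a
\textit{universal traversal sequence} if the walk visits every vertex,
whatever the graph, the numbering and the starting vertex. Let
$U(\delta,N)$ be the least length of such a sequence.

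Kahn, Linial, Nisan and Saks \cite{KLNS}, improving on \cite{AKLLR},
showed that $U(\delta,N)=O(\delta N^3\log N)$. For $\delta$ at least 3
and at most about $N/3$, Borodin, Ruzzo and Tompa \cite{BRT} proved the
lower bound $\Omega(\delta^2N^2+\delta N^2\log(N/\delta))$. For fixed
$\delta$, the exponent of $N$ was then raised to about $2.5$ by Tompa
\cite{Tompa}, Buss and Tompa \cite{BT}, and Dai and Flannery \cite{DF}.
These are the best lower bounds that we know of.
Proposition~\ref{prop hiding} shows that the true exponent is 3.

\begin{corollary}\label{cor uts}
There is an absolute constant $c>0$ such that, for all large $N$ and
all $\delta$ with $3\le\delta\le N/16$ and $\delta N$ even,
$$U(\delta,N)\ge c\,\frac{\delta N^3}{(\log\log N)^2}.$$
\end{corollary}

\begin{proof}
Recall that connected $\delta$-regular graphs on $m$ vertices exist
whenever $m>\delta$ and $\delta m$ is even. Let $k=\kappa(N)$, and let
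$m$ be the least even integer with $m\ge\max(\delta+1,12k/\delta)$.
Then $m\le2\delta k$, and $m\le N/8$ if $N$ is large. Fix a numbered
connected $\delta$-regular graph $\Gamma$ on $m$ vertices. Its rank
$\rho$ is greater than $m\delta/6\ge2k$.

Let $j\ge0$ be the largest integer with $m2^{j+2}\le N/2$. Then
$j\le\log_2N\le2^{k-2}$ and $2^j>N/(16m)$. So
$$\frac{\rho^28^j}{4k}>c_4\,\frac{\delta^2N^3}{mk}\ge
c_4\,\frac{\delta N^3}{2k^2}$$
for an absolute constant $c_4>0$.

Consider a sequence whose length is at most the right-hand side, and
apply Proposition~\ref{prop hiding} to a walk that it defines in
$\Gamma$. We obtain a connected cover with an even number $N'\le N/2$
of vertices. It has no loops or multiple edges, and it inherits the
numbering. From a suitable starting vertex, the sequence defines a walk
in this cover that misses a non-separating edge $xy$.

Take a numbered connected $\delta$-regular graph on $N-N'$ new
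vertices, and an edge $x'y'$ in it. Replace the edges $xy$ and $x'y'$
by $xx'$ and $yy'$, keeping the numbers at each endpoint. The resulting
graph is connected and has $N$ vertices, and the walk never reaches the
new ones.
\end{proof}

\subsection{A few open questions}

\paragraph{The primitivity index in the worst case}
Proposition~\ref{prop primitive} relies on the randomness of the word,
and for $\fprim(n)$ we only have the bounds $c(n/\log n)^{1/3}$ and
$n$. By Bou-Rabee's appendix to \cite{GK}, a sublinear upper bound
would give a sublinear bound on the least index of a subgroup that
excludes a given word of length $n$. The best bound that we know of for
the latter problem is linear \cite{Buskin}.

\paragraph{The logarithmic factors}
The factor $(\log\log n)^{2/3}$ in our upper bounds comes from having
to exclude the zero vector in Lemma~\ref{lemma quarter}. The factor
$(\log n)^{1/3}$ in our lower bounds comes from counting all Schreier
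graphs, whereas our construction uses only iterated double covers of a
small one. Is $\fsimp(n)$ of order exactly $(n/\log n)^{1/3}$?

\paragraph{Computing the index}
For each subgroup $H$ that contains $w$, the algorithm of \cite{RVW}
computes $\|w\|_H$ in time polynomial in $|w|$ and in the index of $H$.
Theorem~\ref{thm random} shows that trying all subgroups in order of
increasing index takes superpolynomial time on almost every word. Can
$\dprim(w)$ or $\dsimp(w)$ be computed, or approximated, in polynomial
time?

\end{document}
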